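\documentclass[a4paper,11pt]{article}
\title{Banach spaces without infinite equilateral sets\\ have the strong Schur property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem*{claim}{\underline{Claim}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Banach space with no infinite equilateral set has the strong Schur property. Hence infinite equilateral sets exist in every infinite dimensional Banach space not containing $\ell_1$, and in particular in every reflexive one. This answers a question of Koszmider and Ryduchowski. We also show that the converse fails even up to renorming: there is a separable space with the strong Schur property which has an infinite equilateral set in every equivalent norm.
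\end{abstract}

\section*{Introduction}

A set in a normed space is \emph{equilateral} if all distances between its distinct points are equal, and \emph{$\delta$-separated} if they are all at least $\delta$. A Banach space has the \emph{strong Schur property} if there is $c>0$ such that, for every $\delta>0$, each bounded $\delta$-separated sequence has a subsequence $(x_n)$ with $\|\sum t_nx_n\|\ge c\delta\sum|t_n|$ for all finitely supported $(t_n)$. The basic example is $\ell_1$. In such a space weakly convergent sequences converge in norm, and every infinite dimensional closed subspace contains $\ell_1$.

Mercourakis and Vassiliadis \cite{MV} found infinite equilateral sets in all spaces containing $c_0$, and Freeman, Odell, Sari and Schlumprecht \cite{FOSS} found them in all infinite dimensional uniformly smooth spaces. We show that failure of the strong Schur property is enough (Th.~1). In particular, one normalized weakly null sequence is enough. This gives a characterization of the spaces not containing $\ell_1$ (Cor.~1). We then prove a second $\ell_1$-estimate for spaces without infinite equilateral sets (Th.~2), and use it to disprove the isomorphic converse of Theorem~1 (Cor.~3).

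Throughout, $X$ is a real Banach space with closed unit ball $B_X$. We write iterated limits by means of ultrafilters, in the spirit of the types of Krivine and Maurey \cite{KM}. An ultrafilter on the set $X$ is \emph{bounded} if it contains a bounded set. Vectors are identified with principal ultrafilters. For bounded $p,q$ and $\lambda\in\mathbb R$, let $\lambda p$ be the image of $p$ under $x\mapsto\lambda x$, and define $p\oplus q$ by
\[
\lim_{z\to p\oplus q}\varphi(z)=\lim_{x\to p}\lim_{y\to q}\varphi(x+y)
\]
for all $\varphi:X\to\mathbb R$ bounded on bounded sets. This operation is associative but not commutative. Put
\[
p\ominus q=p\oplus(-q),\qquad \|p\|=\lim_{x\to p}\|x\|,\qquad d(p)=\|p\ominus p\|.
\]
Let $\cN$ be the set of bounded ultrafilters converging weakly to $0$. It is closed under $\oplus$ and scalar multiples, and it contains $p\ominus p$ for every bounded $p$. In the usual Stone topology the set $\cN_1=\{p\in\cN:\|p\|=1\}$ is compact, and $p\mapsto\|y\oplus\lambda p\oplus q\|$ is continuous for fixed $y\in X$, $\lambda$ and $q$.

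Two elementary facts are used repeatedly. First, if $\varphi$ is convex and Lipschitz, a subgradient at $y$ shows that
\begin{equation}\label{del}
\lim_{x\to p}\varphi(y+x)\ge\varphi(y)\qquad(p\in\cN,\ y\in X).
\end{equation}
Thus removing a term which belongs to $\cN$ from a $\oplus$-sum does not increase its norm; we call this \emph{deletion}. Second, a bounded family of functions with a common Lipschitz constant on a compact set $Q$ converges uniformly along any ultrafilter. So if the limit is $>1$ everywhere on $Q$ (or $<1$ everywhere on $Q$), the same holds for almost all members of the family. Here ``almost all'' refers to the ultrafilter.

\section*{Equilateral sets and the strong Schur property}

Terenzi \cite{Te} renormed $\ell_1$ so that it has no infinite equilateral set. Further spaces without such sets were given by Glakousakis and Mercourakis \cite{GM} and by Koszmider and Wark \cite{KW}, and all of them contain $\ell_1$. Koszmider and Ryduchowski \cite[Question 27(1)]{KR} asked whether there is an infinite dimensional reflexive example. Our main result shows that there is none. It contains the two existence theorems of \cite{MV} and \cite{FOSS} quoted above; the first of them is used in its proof.

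\begin{theo}
Every Banach space which fails the strong Schur property contains an infinite equilateral set.
\end{theo}

\begin{cor}
A Banach space $X$ contains no isomorphic copy of $\ell_1$ if and only if every infinite dimensional closed subspace of $X$ has an infinite equilateral set in every equivalent norm. In particular, every infinite dimensional reflexive space has an infinite equilateral set.
\end{cor}

\begin{proof}
One implication follows from Theorem 1, and the other from Terenzi's example.
\end{proof}

The proof of Theorem 1 starts from a fixed point argument. This method goes back to Brass \cite{Br} and Dekster \cite{De}, and was developed in \cite{SV} and \cite{MV}. In \cite{MV} and \cite{FOSS} each new point is perturbed in earlier directions. Here we move the earlier points whenever a new one is added.

\begin{lem}
Let $S\subseteq X$ be closed and let $W$ be a nonempty relatively open subset of $S$. Suppose that for every compact $Q\subseteq W$ and every $\eps>0$ there are $z\in W$ and a continuous map $\gamma:Q\times[0,1]\to S$ such that, for all $v\in Q$ and $t\in[0,1]$,
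\[
\|\gamma(v,t)-v\|\le\eps,\qquad \|\gamma(v,0)-z\|<1<\|\gamma(v,1)-z\|.
\]
Then $X$ has an infinite equilateral set.
\end{lem}

\begin{proof}
Take $z_1\in W$ and $Q_1=\{z_1\}$. At step $j\ge2$ apply the hypothesis to $Q_{j-1}$ and a number $\eps_j>0$ with
\[
\eps_j<\dist(Q_{j-1},S\setminus W),\qquad \eps_j\le2^{-j}\min\{1,m_2,\dots,m_{j-1}\}.
\]
We get $z_j$, $\gamma_j$ and, by compactness, $m_j>0$ such that
\[
\|\gamma_j(v,0)-z_j\|\le1-m_j,\qquad\|\gamma_j(v,1)-z_j\|\ge1+m_j\qquad(v\in Q_{j-1}).
\]
Put $Q_j=\gamma_j(Q_{j-1}\times[0,1])\cup\{z_j\}$, a compact subset of $W$.

For $t=(t_{ij})_{i<j}$ with entries in $[0,1]$, set $y_i^i=z_i$ and $y_i^j=\gamma_j(y_i^{j-1},t_{ij})$ for $j>i$. The limit $y_i(t)=\lim_jy_i^j$ is uniform in $t$, hence continuous in the product topology. For $i<j$, both $\|y_i(t)-y_i^j\|$ and $\|y_j(t)-z_j\|$ are at most $m_j/4$. Therefore $\|y_i(t)-y_j(t)\|$ is less than $1$ if $t_{ij}=0$, and greater than $1$ if $t_{ij}=1$.

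Let $\Phi_{ij}(t)$ be the point of $[0,1]$ nearest to $t_{ij}+1-\|y_i(t)-y_j(t)\|$. By Schauder's theorem, the self-map $\Phi$ of the Hilbert cube has a fixed point $t$. None of its coordinates can be $0$ or $1$. Hence $\|y_i(t)-y_j(t)\|=1$ for all $i<j$.
\end{proof}

We now describe the sets to which Lemma 1 is applied. Suppose that $q,e,w\in\cN$ and $0<\theta<1$ satisfy
\begin{equation}\tag{H}
\sigma=q\oplus e\oplus w,\qquad d(\sigma)=1,\qquad\|\sigma\|<1-\theta,\qquad d(q\oplus w)<1-\theta.
\end{equation}
For $\alpha=(y_1,y_2,y_3)\in X^3$ put $x_\alpha=y_1+y_2+y_3$ and $a_\alpha=y_2$. Write $\lim_\alpha$ for $\lim_{y_1\to q}\lim_{y_2\to e}\lim_{y_3\to w}$, which is a limit along an ultrafilter on $X^3$. By deletion we may restrict attention to those $\alpha$ for which $x_\alpha$, $a_\alpha$ and $x_\alpha-a_\alpha$ have norm less than $1-\theta$.

The function $\tau(y)=\lim_\alpha\|y-x_\alpha\|=\|y\ominus\sigma\|$ is convex and $1$-Lipschitz, with $\tau(y)\ge\|y\|$ and $\tau(0)<1-\theta$. Let $g$ be the Minkowski functional of $\{\tau\le1\}$. Then $\|y\|\le g(y)\le\|y\|/\theta$, and $g$ is sublinear and $1/\theta$-Lipschitz. Set
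\[
S=\{\tau=1\}=\{g=1\},\qquad \pi(y)=y/g(y)\quad(y\ne0).
\]
Rescaling onto this level set is also the first step in \cite{FOSS}. By convexity of $\tau$ along rays from $0$, the numbers $\tau(y)-1$ and $g(y)-1$ have the same sign, and
\begin{equation}\label{gauge}
\theta|g(y)-1|\le|\tau(y)-1|\le|g(y)-1|,\qquad\|y-\pi(y)\|\le|g(y)-1|.
\end{equation}
In particular $\|\pi(v+y)-v\|\le2\|y\|/\theta$ for $v\in S$ and $\|y\|<\theta$.

The function $G(s)=\lim_\alpha g(x_\alpha-sa_\alpha)$ is convex. Since $d(\sigma)=1$, we have $G(0)=1$ and $|G(s)-1|\le|s|/\theta$. Finally put $\kappa=\theta^2/8$ and
\begin{align*}
S_0&=\{v\in S:\|v\|<1-\theta/2\},\\
\Gamma&=\{v\in S_0:\|v\ominus\tfrac12\sigma\ominus\tfrac12\sigma\|<1\},\\
R&=\{v\in S_0:\lim_\alpha g(v-\lambda a_\alpha)\ge1+\kappa\lambda\text{ for all }\lambda>0\},\\
\Omega&=S_0\setminus(\overline\Gamma\cup R).
\end{align*}
The set $R$ is closed in $S_0$. The sets $\Gamma$ and $\Omega$ are disjoint and open in $S$.

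\begin{lem}
Assume \textup{(H)}.
\begin{enumerate}
\item[(a)] If $v\in S_0$ and $0<\eps<\theta$, then $\lim_\alpha\|\pi(v+\eps x_\alpha)-x_\alpha\|\le1-\theta\eps/4$.
\item[(b)] If $Q\subseteq\Gamma$ is compact, then for all sufficiently small $\eps>0$,
\[\inf_{v\in Q}\lim_\alpha\|\pi(v-\eps x_\alpha)-x_\alpha\|>1.\]
\item[(c)] For each $v\in\Omega$ there is $\omega\in[\theta/2,1)$ such that
\[
\lim_\alpha\|\mu v-x_\alpha+sa_\alpha\|\ge\mu(1-\omega)+\omega-\kappa s\qquad(\mu,s>0).
\]
If $\mu\le1-\theta s/2$, the right side is at least $\mu+\kappa s$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\rho=\lim_\alpha g(v+\eps x_\alpha)$. By \eqref{del} and $G(0)=1$ we have $1\le\rho\le1+\eps$, so $\mu=\rho-\eps$ lies in $[0,1]$. Since $v-\mu x_\alpha=\mu(v-x_\alpha)+(1-\mu)v$, the limit in question is
\[
\frac{\lim_\alpha\|v-\mu x_\alpha\|}{\rho}\le\frac{1-(1-\mu)\theta/2}{\rho}
=1-\frac{(\rho-1)+(1-\mu)\theta/2}{\rho}.
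\]
Now use $(\rho-1)+(1-\mu)=\eps$ and $\rho\le2$.

(b) Let $v\in Q$, $0<\eps<\theta$, $\rho=\lim_\alpha g(v-\eps x_\alpha)\in[1,1+\eps/\theta]$ and $L=\rho+\eps$. Consider the convex function
\[\psi(\lambda)=\|v\ominus\lambda\sigma\ominus(L-\lambda)\sigma\|.\]
Since $\tau(\pi(v-\eps x_\alpha))=1$, we have $\psi(\eps)=\rho$. The limit in question is $\psi(0)/\rho$. Moreover
\[
\psi(0)-\psi(L/2)\ge1-\|v\ominus\tfrac12\sigma\ominus\tfrac12\sigma\|-2(L-1),
\]
which is positive on all of $Q$ when $\eps$ is small. As $0<\eps\le L/2$, convexity gives $\psi(\eps)<\psi(0)$. So the limit exceeds $1$ at every $v\in Q$, and it is continuous in $v$.

(c) Choose $f_{\alpha\beta}\in B_{X^*}$ norming $v-\frac12(x_\alpha+x_\beta)$, and take all limits in the order $\lim_\alpha\lim_\beta$. Since $v\in S_0\setminus\Gamma$, both $f_{\alpha\beta}(v-x_\alpha)$ and $f_{\alpha\beta}(v-x_\beta)$ tend to $1$. Define $\omega$ and $\chi$ by
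\[f_{\alpha\beta}(v)\to1-\omega,\qquad f_{\alpha\beta}(a_\alpha)\to-\chi.\]
Then $f_{\alpha\beta}(x_\alpha)$ and $f_{\alpha\beta}(x_\beta)$ both tend to $-\omega$, and $\theta/2\le\omega\le1-\theta$.

As $v\notin R$, there is $\lambda>0$ with $\rho=\lim_\alpha g(v-\lambda a_\alpha)<1+\kappa\lambda$. Also $\rho\ge1$ by \eqref{del}. From $\tau(\pi(v-\lambda a_\alpha))=1$ we obtain
\[
\rho=\lim_\alpha\lim_\beta\|v-\lambda a_\alpha-\rho x_\beta\|\ge1-\omega+\lambda\chi+\rho\omega.
\]
Thus $\lambda\chi\le(\rho-1)(1-\omega)<\kappa\lambda$. Applying $f_{\alpha\beta}$ to $\mu v-x_\alpha+sa_\alpha$ gives the required inequality. If $\mu\le1-\theta s/2$, then $\omega(1-\mu)\ge2\kappa s$, which gives the last assertion.
\end{proof}

\begin{prop}
If \textup{(H)} holds and $R$ has empty interior in $S$, then $X$ has an infinite equilateral set.
\end{prop}

\begin{proof}
By assumption $\Gamma\cup\Omega$ is dense in $S_0$. For $0<s\le\theta^2/4$ put $z^s_\alpha=\pi(x_\alpha-sa_\alpha)$. Then
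\[
\lim_\alpha\|z_\alpha^s-x_\alpha\|\le\frac{2s}\theta,\qquad
\lim_\alpha\|z_\alpha^s\|\le\frac{1-\theta}{1-\theta/4}<1-\frac\theta2,
\]
so $z_\alpha^s\in S_0$ for almost all $\alpha$. We distinguish two cases.

\emph{Case 1: $G(s)\le1-\theta s/2$ for some $s\in(0,\theta^2/4]$.} By convexity the same holds for all smaller $s>0$. Put $W=\Gamma\cup\Omega$.

\emph{Case 2: there is no such $s$.} Put $W=\Gamma$.

\begin{claim}
For each $s\in(0,\theta^2/4]$, almost all $z_\alpha^s$ belong to $\overline W$.
\end{claim}

\underline{Proof of the Claim:} Only Case 2 needs an argument. The convex function $s\mapsto\lim_\alpha\lim_\beta\|(x_\alpha-sa_\alpha)-(x_\beta-sa_\beta)\|$ equals $1$ at $0$ and $d(q\oplus w)$ at $1$. So it is at most $1-\theta s$ on $[0,1]$. Hence, for almost all $\alpha$,
\[
\lim_\beta\|G(s)z_\alpha^s-x_\beta+sa_\beta\|<1-3\theta s/4.
\]
If such a $z^s_\alpha$ were in $\overline\Omega$, the same inequality would hold with some $v\in\Omega$ in its place. Lemma 2(c) would then give
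\[(1-G(s))(1-\omega)>(3\theta/4-\kappa)s\ge\theta s/2,\]
which is impossible in Case 2. So almost all $z_\alpha^s$ lie in $S_0\setminus\overline\Omega\subseteq\overline\Gamma$. This proves the Claim.

In particular $W\neq\emptyset$. We check the hypothesis of Lemma 1. Let $Q\subseteq W$ be compact. Then $Q\cap\Gamma$ and $Q\cap\Omega$ are compact. Fix an arbitrarily small $\eps>0$ for which Lemma 2(a) holds, and Lemma 2(b) holds for $Q\cap\Gamma$. For small enough $s>0$ we have
\begin{equation}\label{three}
\begin{aligned}
\lim_\alpha\|\pi(v+\eps x_\alpha)-z_\alpha^s\|&<1&&(v\in Q),\\
\lim_\alpha\|\pi(v-\eps x_\alpha)-z_\alpha^s\|&>1&&(v\in Q\cap\Gamma),\\
\lim_\alpha\|v-z_\alpha^s\|&>1&&(v\in Q\cap\Omega).
\end{aligned}
\end{equation}
The first two lines follow from $\lim_\alpha\|z_\alpha^s-x_\alpha\|\le2s/\theta$. The third is vacuous in Case 2, and in Case 1 it is Lemma 2(c) with $\mu=G(s)$.

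Choose one $\alpha$ for which $z_\alpha^s\in\overline W$ and all these inequalities hold without the limits. By compactness they persist when $z_\alpha^s$ is replaced by a close enough $z\in W$. Define
\[
\gamma(v,t)=\begin{cases}\pi(v+(1-2t)\eps x_\alpha),&v\in Q\cap\Gamma,\\ \pi(v+(1-t)\eps x_\alpha),&v\in Q\cap\Omega.\end{cases}
\]
This map is continuous and moves points by at most $2\eps/\theta$, so Lemma 1 applies.
\end{proof}

Thus the only obstruction is that $g$ has a corner in the direction $-e$ at every point of an open set. The following quantity measures such corners.

\begin{defn}
For $p\in\cN$, let $\nu(p)$ be the supremum of those $\eta\ge0$ for which there are a convex $1$-Lipschitz function $\varphi$ on $X$ and a nonempty open set $V\subseteq X$ with
\begin{equation}\label{corner}
\lim_{x\to p}\varphi(y+\lambda x)\ge\varphi(y)+\eta\lambda\qquad(y\in V,\ \lambda>0).
\end{equation}
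\end{defn}

Clearly $\nu(\lambda p)=|\lambda|\nu(p)$ for $\lambda\in\mathbb R$.

\begin{cor}
Suppose that $X$ has no infinite equilateral set. If $e,w\in\cN$ and $D=d(e\oplus w)$, then
\[
D\le\max\{\|e\oplus w\|,d(w)\}+2\big(D^2\nu(e)\big)^{1/3}.
\]
\end{cor}

\begin{proof}
By homogeneity we may assume that $D=1$, and also that the maximum is less than $1$. Take any $\theta>0$ such that it is less than $1-\theta$. Then (H) holds with $q=0$. By Proposition 1, $R$ contains a nonempty open subset $V_0$ of $S$. Since $g$ is positively homogeneous, \eqref{corner} holds with $p=-e$, $\varphi=\theta g$, $V=\pi^{-1}(V_0)$ and $\eta=\theta^3/8$. Hence $\theta\le2\nu(e)^{1/3}$.
\end{proof}

\begin{lem}
\textup{(a)} If $p\in\cN$, then $k\nu(p)\le\|p\oplus\dots\oplus p\|$, where the sum has $k$ terms.

\textup{(b)} Let $(x_n)$ be bounded, and let $p$ be the image of a free ultrafilter on $\mathbb N$ under $n\mapsto x_n$. If $\nu(p\ominus p)>\eta>0$, then some $f\in B_{X^*}$ satisfies $\limsup f(x_n)-\liminf f(x_n)\ge\eta$.
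\end{lem}

\begin{proof}
(a) Assume \eqref{corner} and fix $y\in V$. For small $\lambda$ we can apply \eqref{corner} $k$ times, starting with the innermost limit. This gives
\[
k\eta\lambda\le\lim_{x_1\to p}\cdots\lim_{x_k\to p}\varphi\big(y+\lambda(x_1+\dots+x_k)\big)-\varphi(y)\le\lambda\|p\oplus\dots\oplus p\|.
\]

(b) Take $\varphi$ and $V$ satisfying \eqref{corner} for $p\ominus p$ and some $\eta'>\eta$. Fix $y\in V$ and $t>0$ with $y+2t\sup_n\|x_n\|\,B_X\subseteq V$. Inductively choose $z_k=x_{n_k}-x_{m_k}$, with $n_k,m_k\ge k$, so that
\[
\varphi(v+\lambda z_k)\ge\varphi(v)+\eta'\lambda-2^{-k}t(\eta'-\eta)
\]
for all $(v,\lambda)$ in the compact set $(y+t\operatorname{conv}\{0,z_1,\dots,z_{k-1}\})\times[0,t]$. Adding these inequalities shows that $t\|z\|\ge\varphi(y+tz)-\varphi(y)\ge t\eta$ for every convex combination $z$ of the $z_k$. By the Hahn--Banach theorem there is $f\in B_{X^*}$ with $f(z_k)\ge\eta$ for all $k$.
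\end{proof}

For $u\in\cN$ we write $u_k=u\oplus(-u)\oplus u\oplus\cdots$ for the alternating sum with $k$ terms, and $b_k=\|u_k\|$. The sequence $(b_k)$ is nondecreasing and subadditive. For odd $k$ we have $u_k\ominus u_l=u_{k+l}$. By Lemma 3(a) and deletion,
\begin{equation}\label{alt}
k\nu(u)\le b_{2k},\qquad k\nu(u\ominus u)\le b_{2k}.
\end{equation}

\begin{proof}[Proof of Theorem 1]
Let $X$ have no infinite equilateral set. We first show that there is $c>0$ with
\begin{equation}\label{nu}
\nu(p)\ge c\|p\|\qquad(p\in\cN).
\end{equation}
Suppose not. Then the compact set
\[B=\bigcap_{\eta>0}\overline{\{p\in\cN_1:\nu(p)<\eta\}}\]
is nonempty.

\begin{claim}
If $u\in B$, then $u\ominus u\in B$.
\end{claim}

\underline{Proof of the Claim:} Fix $\lambda\in\mathbb R$ and $w\in\cN$. For $p\in\cN_1$, deletion gives $\|\lambda p\oplus w\ominus w\|\le d(\lambda p\oplus w)\le2(|\lambda|+\|w\|)$. The first expression is continuous in $p$. So Corollary 2, applied with $e=\lambda p$, yields
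\begin{equation}\label{limit}
\|\lambda u\oplus w\ominus w\|\le\max\{|\lambda|+\|w\|,d(w)\}.
\end{equation}
The limit $\ell=\lim b_k/k$ exists by subadditivity. If $\ell>0$, then $b_{2k}\ge b_k+4$ for all large odd $k$. For such $k$, \eqref{limit} with $w=u_k$ gives $\|(\pm4u)\oplus u_{2k}\|\le b_{2k}$. The vector $x_1-x_2+x_3-x_4$ is the average of $4x_1,-4x_2,4x_3,-4x_4$. So convexity of $x\mapsto\|x\oplus u_{2k}\|$ gives $b_{2k+4}\le b_{2k}$ for all large odd $k$, contradicting $\ell>0$.

Hence $\ell=0$, and $\nu(u)=\nu(u\ominus u)=0$ by \eqref{alt}. Corollary 2 with $e=u$ and $w=0$ gives $\|u\ominus u\|\le1$. Deletion gives the reverse inequality. The Claim follows.

Put $T_u(y)=\|y\oplus u\|$. The family $\{T_u:u\in B\}$ is compact for pointwise convergence. By Zorn's lemma it has a member $T=T_u$ which is maximal in the pointwise order. By deletion,
\[T_{u\ominus u}(y)\ge\max\{T(y),T(-y)\}.\]
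The Claim and maximality imply that $T_{u\ominus u}=T$ and that $T$ is even. Therefore
\[\lim_{x\to u}T(y+x)=T(y)=\lim_{x\to u}T(y-x)\qquad(y\in X).\]
As for the $c_0$-types of \cite{KM}, we start from $T(0)=1$ and choose inductively vectors $x_n$ with $\|x_n\|\ge1/2$ such that, for all $n$ and all signs,
\[\Big\|\sum_{i\le n}\pm x_i\Big\|\le T\Big(\sum_{i\le n}\pm x_i\Big)<2.\]
The series $\sum x_n$ is weakly unconditionally Cauchy and diverges. So $X$ contains $c_0$, by the theorem of Bessaga and Pe\l czy\'nski \cite{BP}. But every Banach space containing an isomorphic copy of $c_0$ has an infinite equilateral set \cite[Theorem 2]{MV}. This contradiction proves \eqref{nu}.

Now let $(x_n)$ be bounded and $\delta$-separated. By \eqref{nu} and Lemma 3(b), along every subsequence some $f\in B_{X^*}$ has $\limsup f(x_n)-\liminf f(x_n)\ge c\delta/2$. Hence
\begin{equation}\label{osc}
\liminf f(x_n)<jc\delta/8<(j+1)c\delta/8<\limsup f(x_n)
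\end{equation}
for some integer $j$ from a fixed finite set. Discarding the candidates one at a time, we find one $j$ and a subsequence such that every further subsequence satisfies \eqref{osc} for some $f\in B_{X^*}$.

We use the following result of Rosenthal \cite{Ro}. Let $r<s$, and let $(h_n)$ be a uniformly bounded sequence of real functions on a set. If every subsequence has $\liminf<r$ and $\limsup>s$ at some point, then some subsequence satisfies $\|\sum t_kh_{n_k}\|_\infty\ge\frac{s-r}2\sum|t_k|$. Viewing the $x_n$ as functions on $B_{X^*}$, we get a subsequence with $\|\sum t_kx_{n_k}\|\ge\frac{c\delta}{16}\sum|t_k|$. So $X$ has the strong Schur property.
\end{proof}

Theorem 1 suggests that the separable spaces which can be renormed to have no infinite equilateral set might be exactly those with the strong Schur property. The next result, which treats many sequences at once, will show that this is false.

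\begin{theo}
Let $X$ have no infinite equilateral set. Then there is $c>0$ with the following property. For every $n$, every $\delta>0$ and all bounded $\delta$-separated sequences $(x^1_k)_k,\dots,(x^n_k)_k$ in $X$, there are $k_1<l_1<\dots<k_n<l_n$ with
\[
\Big\|\sum_{i=1}^n(x^i_{k_i}-x^i_{l_i})\Big\|\ge cn\delta.
\]
\end{theo}

\begin{proof}
A failure is witnessed by countably many sequences, so we may assume that $X$ is separable. It suffices to find $c'>0$ such that
\begin{equation}\label{array}
\|t_1p_1\oplus\dots\oplus t_np_n\|\ge c'\sum t_i\qquad(n\in\mathbb N,\ t_i>0)
\end{equation}
for all $p_i\in\cN_1$. Indeed, we then take $t_ip_i=q_i\ominus q_i$, where $q_i$ is the image of a free ultrafilter under $k\mapsto x_k^i$, and put $c=c'/2$.

It is even enough that each $u\in\cN_1$ has a neighbourhood on which \eqref{array} holds with some constant. For then finitely many of these neighbourhoods cover $\cN_1$, one of them carries a fixed proportion of $\sum t_i$, and the other terms can be deleted. So suppose that some $u\in\cN_1$ has no such neighbourhood. We shall construct an infinite equilateral set.

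By \eqref{alt} and \eqref{nu} the numbers $b_k=\|u_k\|$ are unbounded. Fix an odd $k\ge5$ with $\Delta_0=b_{2k}-b_{2k-4}>0$. Put $e=u_4$ and $w=u_{k-4}$, so that $e\oplus w=u_k$.

\begin{claim}
There are $q\in\cN$ with $\|q\|\le\Delta_0/4$, and sequences $p_m\in\cN_1$ and $s_m>0$, such that $\sigma=q\oplus u_k$ and $r_m=p_m\ominus p_m$ satisfy
\begin{enumerate}
\item[(i)] $d(s_mr_m\oplus\sigma)<d(\sigma)+s_m/m$ for all $m$;
\item[(ii)] $\|y\oplus\lambda p_m\ominus\sigma\|\to\|y\oplus\lambda u\ominus\sigma\|$ for all $y\in X$ and $\lambda\in\mathbb R$.
\end{enumerate}
\end{claim}

\underline{Proof of the Claim:} Let $\dist(p,p')$ be the supremum of $|\lim_p\varphi-\lim_{p'}\varphi|$ over all $1$-Lipschitz $\varphi$. This pseudometric is lower semicontinuous in each variable, and $\dist(p\oplus p',p')\le\|p\|$. Replacing one term $\pm p$ of a $\oplus$-sum by $\pm p'$ changes its norm by at most $\dist(p,p')$.

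Let $(y_i,\lambda_i)$ be a dense sequence in $X\times\mathbb R$. Starting with $q_0=0$, we construct $q_m\in\cN$ and $\Delta_m>0$, and write $\sigma_m=q_m\oplus u_k$. At step $m$ let $\eta_m=2^{-m-2}\min_{l<m}\Delta_l$. Let $O_m$ be the neighbourhood of $u$ consisting of those $p\in\cN_1$ with
\[
\big|\,\|y_i\oplus\lambda_ip\ominus\sigma_{m-1}\|-\|y_i\oplus\lambda_iu\ominus\sigma_{m-1}\|\,\big|<1/m\qquad(i\le m).
\]
By the choice of $u$ there are $p_1',\dots,p_n'\in O_m$ and $t_i>0$ with
\[\sum t_i=\eta_m/2,\qquad\|t_1p_1'\oplus\dots\oplus t_np_n'\|<\frac1{4m}\sum t_i.\]
Put $r_i'=p_i'\ominus p_i'$. By the triangle inequality $\|t_1r_1'\oplus\dots\oplus t_nr_n'\|<\frac1{2m}\sum t_i$, so
\[
d(t_1r_1'\oplus\dots\oplus t_nr_n'\oplus\sigma_{m-1})<d(\sigma_{m-1})+\frac1m\sum t_i.
\]
Add the terms one at a time, from right to left. We find $j$ such that, with $q_m=t_{j+1}r_{j+1}'\oplus\dots\oplus t_nr_n'\oplus q_{m-1}$,
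\[
\Delta_m:=d(\sigma_m)+t_j/m-d(t_jr_j'\oplus\sigma_m)>0.
\]
Set $p_m=p_j'$ and $s_m=t_j$. Note that $\dist(q_m,q_{m-1})\le\eta_m$.

Let $q\in\cN$ be a cluster point of the bounded sequence $(q_m)$. Then
\[\dist(q,q_m)\le2^{-m-2}\min\{\Delta_0,\Delta_m\}\qquad(m\ge0).\]
For $m=0$ this gives $\|q\|\le\Delta_0/4$. For $m\ge1$ it gives (i), since $4\dist(q,q_m)<\Delta_m$. Together with $p_m\in O_m$ it gives (ii) at each $(y_i,\lambda_i)$, and hence everywhere. This proves the Claim.

We have $d(\sigma)\ge b_{2k}\ge1$ by deletion, and
\[\|q\oplus w\ominus\sigma\|\le b_{2k-4}+2\|q\|<d(\sigma).\]
Divide $q,u,p_m$, and with them $e,w,r_m,\sigma$, by $d(\sigma)$, keeping the notation. Now $d(\sigma)=1$ and $\|r_m\|\le2$, and (i), (ii) still hold. Choose $\theta>0$ with $\|q\oplus w\ominus\sigma\|<1-\theta$. By deletion (H) holds, and we use the notation introduced after it.

Since $\lim_\alpha\tau(x_\alpha-a_\alpha)<1-\theta$, \eqref{gauge} gives $G(1)\le1-\theta$. Also (i), deletion and convexity give $\|tr_m\oplus\sigma\ominus\sigma\|\le1+t/m$ for $0\le t\le s_m$. Using \eqref{gauge} again, we obtain for $0\le s\le1$ and $0\le t\le s_m$
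\begin{equation}\label{cheap}
G(s)\le1-\theta s,\qquad\lim_{y\to r_m}\lim_\alpha g(x_\alpha+ty)\le1+\frac t{m\theta}.
\end{equation}

Put $c_1=\theta\kappa/8$. If $v\in R$ and $\eps>0$, then $\|v\ominus\frac\eps4e\ominus\sigma\|\ge1+2c_1\eps$ by \eqref{gauge}. Since $e=u_4$, convexity gives
\begin{equation}\label{seen}
\max_{\pm}\|v\oplus(\pm\eps u)\ominus\sigma\|\ge1+2c_1\eps.
\end{equation}

Let $R'=(\operatorname{int}_SR)\setminus\overline\Gamma$ and $W=\Gamma\cup\Omega\cup R'$. These three sets are disjoint and open in $S$, and $W$ is dense in $S_0$. We check the hypothesis of Lemma 1. Let $Q\subseteq W$ be compact. Fix an arbitrarily small $\eps\in(0,\theta/3)$ for which Lemma 2(b) holds for $Q\cap\Gamma$. Put $K=3/(\theta^2c_1)$.

The convergence in (ii) is uniform on compact sets. So by \eqref{seen} and deletion we can fix $m\ge2K/\theta^2$ with $\|v\ominus\eps r_m\ominus\sigma\|>1+c_1\eps$ for all $v\in Q\cap R'$. For $r_m$-almost all $y$ we then have $\|y\|\le3$ and
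\begin{equation}\label{slope}
g(v-\eps y)\ge\tau(v-\eps y)>1+c_1\eps\qquad(v\in Q\cap R').
\end{equation}

Write $\Lim=\lim_{y\to r_m}\lim_\alpha$. For small $s>0$ put
\[
z_{y,\alpha}=\pi(x_\alpha-sa_\alpha+Ksy),\qquad\mu=\Lim g(x_\alpha-sa_\alpha+Ksy).
\]
By \eqref{del}, convexity and \eqref{cheap},
\[
1-\frac s\theta\le G(s)\le\mu\le\frac12G(2s)+\frac12\Big(1+\frac{2Ks}{m\theta}\Big)\le1-\frac{\theta s}2.
\]
Consequently
\begin{equation}\label{near}
\Lim\|z_{y,\alpha}-x_\alpha-Ksy\|\le2s/\theta.
\end{equation}
In particular $\Lim\|z_{y,\alpha}-x_\alpha\|\to0$ as $s\to0$. So for small $s$ almost all $z_{y,\alpha}$ lie in $S_0\subseteq\overline W$, and the first two lines of \eqref{three} hold with $\Lim$ and $z_{y,\alpha}$ in place of $\lim_\alpha$ and $z_\alpha^s$. The third line holds too, because for $v\in\Omega$, \eqref{del} and Lemma 2(c) give
\[
\mu\Lim\|v-z_{y,\alpha}\|\ge\lim_\alpha\|\mu v-x_\alpha+sa_\alpha\|\ge\mu+\kappa s.
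\]

Finally let $v\in Q\cap R'$, let $y$ satisfy \eqref{slope}, and put $\rho=g(v-\eps y)$. The convex function $t\mapsto g(v-ty)$ has slope at least $c_1$ on $[\eps,\infty)$. Hence
\[
g\big(\pi(v-\eps y)-Ksy\big)=\rho^{-1}g\big(v-(\eps+\rho Ks)y\big)\ge1+c_1Ks.
\]
By \eqref{gauge}, $\tau(\pi(v-\eps y)-Ksy)\ge1+3s/\theta$. With \eqref{near} this yields
\[
\Lim\|\pi(v-\eps y)-z_{y,\alpha}\|>1\qquad(v\in Q\cap R').
\]

Choose $(y,\alpha)$ with $\|y\|\le3$ and $z_{y,\alpha}\in\overline W$ for which all four strict inequalities hold without the limits. Replace $z_{y,\alpha}$ by a close enough $z\in W$. Define $\gamma$ on $Q\cap\Gamma$ and $Q\cap\Omega$ as in Proposition 1, and put
\[\gamma(v,t)=\pi\big(v+(1-t)\eps x_\alpha-t\eps y\big)\qquad(v\in Q\cap R').\]
This map moves points by at most $6\eps/\theta$. Lemma 1 now gives an infinite equilateral set, a contradiction.
\end{proof}

\begin{cor}
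Let $Z_n$ be the $\ell_\infty$-sum of $n$ copies of $\ell_1$, and let $Z$ be the $\ell_1$-sum of the spaces $Z_n$. Then $Z$ is separable, has the strong Schur property, and has an infinite equilateral set in every equivalent norm.
\end{cor}

\begin{proof}
Let $x_k^i$ be the $k$-th unit vector of the $i$-th copy of $\ell_1$ in $Z_n$. These $n$ sequences are $2$-separated, and all the sums in Theorem 2 have norm $2$. So the conclusion of Theorem 2 fails in $Z$, and hence in each of its renormings.

For the strong Schur property (compare \cite[Prop.~3.8]{GPR}), let $(x_k)$ be bounded and $\delta$-separated. Passing to a subsequence, write $x_k=x+y_k$, where $x\in Z$, $y_k\to0$ coordinatewise and $\|y_k\|\ge\delta/2$. Let $i(k,n)\le n$ index a copy of $\ell_1$ on which the $Z_n$-component of $y_k$ attains its norm. By a diagonal argument and a further passage to a subsequence, we get indices $i(n)$ and integers $0=N_0<N_1<\cdots$ with two properties: $i(k,n)=i(n)$ for $n\le N_{k-1}$, and the part of $y_k$ in the summands $n>N_k$ has norm less than $\delta/4$. Put $j(n)=i(k,n)$ for $N_{k-1}<n\le N_k$.

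Let $P$ and $P'$ keep only the $i(n)$-th, respectively the $j(n)$-th, copy of $\ell_1$ in each $Z_n$. They are norm one projections with ranges isometric to $\ell_1$, and $\|Py_k\|+\|P'y_k\|\ge\delta/4$. For one of them, say $P$, we have $\|Py_k\|\ge\delta/8$ infinitely often. Since $Py_k\to0$ coordinatewise, $(Px_k)$ has a $\delta/8$-separated subsequence. The strong Schur property of $\ell_1$ now gives the required lower estimate for a subsequence of $(Px_k)$, and hence of $(x_k)$.
\end{proof}

\noindent\textbf{Remarks} (1) Theorem 1 also applies to many spaces which contain $\ell_1$ but not $c_0$. Examples are all renormings of $L_1[0,1]$, and all hereditarily $\ell_1$ spaces which contain a normalized weakly null sequence.

(2) A space without infinite equilateral sets need not have the Radon--Nikod\'ym property. Bourgain and Rosenthal \cite{BR} constructed a subspace $E$ of $L_1$ which fails this property and whose unit ball is relatively compact in measure. Give $E$ the norm $\|x\|_1+\|Ax\|_2$, where $A:E\to\ell_2$ is compact and injective. The argument of \cite{Te} and \cite{KW} applies as follows.

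Suppose that $(x_n)$ has all mutual distances $1$. We may assume that $x_n\to f\in L_1$ almost everywhere, $\|x_n-f\|_1\to a$ and $Ax_n\to z$. Then $\|y-x_n\|_1\to\|y-f\|_1+a$ for every $y\in E$. So $\|x_i-f\|_1+\|Ax_i-z\|_2=1-a$ for all $i$, and therefore $a=1/2$. The triangle inequality now forces $\|Ax_i-Ax_j\|_2=\|Ax_i-z\|_2+\|Ax_j-z\|_2$ for $i\ne j$. This is impossible for four distinct points of a Hilbert space.

(3) We do not obtain a characterization of the separable spaces which can be renormed to have no infinite equilateral set. Theorems 1 and 2 give two necessary conditions, and we do not know whether together they are sufficient.

\end{document}
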